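\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-uniqueness for quasi-linear Schr\"odinger equations]{Non-uniqueness in the energy space and global weak solutions for quasi-linear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a class of quasi-linear Schr\"odinger equations containing the superfluid film equation, in any dimension, and prove that uniqueness fails in the energy space. A dense set of data gives rise to infinitely many local solutions which are continuous in the energy space and conserve both mass and energy. Near a ground state this happens on arbitrarily long time intervals. We also show that every nonzero Schwartz datum has infinitely many global weak solutions of finite energy, and that the conservation laws select the classical solution when there is one. The proofs combine convex integration with nonlinear geometric optics.
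\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Superfluid films and intense laser pulses in plasmas are among the systems modelled by the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
i\phi_t+\Delta\phi+\phi\,\ell'(|\phi|^2)\Delta\ell(|\phi|^2)+f(|\phi|^2)\phi=0&\text{in }(0,T)\times\R^N,\\
\phi(0,x)=a_0(x)&\text{in }\R^N.
\end{cases}
\end{equation}
The first corresponds to $\ell(s)=s$ and the second to $\ell(s)=\sqrt{1+s}$; see \cite{CJS} for the physical literature. Throughout, $N\ge1$, the functions $\ell$ and $f$ are real, and
\begin{itemize}
\item[(H1)] $\ell\in C^\infty([0,\infty))$ and $(s\ell'(s)^2)'>0$ for all $s\ge0$;
\item[(H2)] $f\in C^\infty((0,\infty))$, $f(0)=0$, and $f$ is locally H\"older continuous on $[0,\infty)$ with some exponent $\gamma\in(0,1]$.
\end{itemize}
This covers both choices of $\ell$ above and $f(s)=\pm s^{(p-1)/2}$ for all $p>1$. Smooth solutions conserve the mass $\|\phi\|_2^2$ and the energy
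\[
\E(\phi)=\frac12\int|\nabla\phi|^2+\frac14\int|\nabla\ell(|\phi|^2)|^2-\frac12\int F(|\phi|^2),\qquad F(s)=\int_0^sf .
\]
The energy space is $X=\{u\in H^1:\ \ell'(|u|^2)\nabla|u|^2\in L^2\}$, with the distance
\[
d(u,v)=\|u-v\|_{H^1}+\|\nabla\ell(|u|^2)-\nabla\ell(|v|^2)\|_2 .
\]

Local well-posedness of quasi-linear Schr\"odinger equations has been established in various settings for regular data \cite{Po,Co,KPV,CJS,MMT,FI}. For small data and cubic flows with a scalar principal part, Ifrim and Tataru \cite{IT1,IT2} go down to $H^s$ with $s>(N+1)/2$. None of these results reaches $X$, although this is where standing waves are constructed and where their stability is measured. Colin, Jeanjean and Squassina \cite{CJS} pointed out the lack of a well-posedness theory in $X$ for $\ell(s)=s$. For this reason they had to restrict their stability theorem to the lifespan of smooth solutions. We show that the Cauchy problem is ill-posed in $X$, because uniqueness fails even when both conservation laws are imposed.

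A \emph{weak solution} on an interval $J$ with left endpoint $0$ is a function
\[
\phi\in C(J;L^2)\cap L^\infty_{\rm loc}(J;H^1\cap L^\infty),\qquad\phi(0)=a_0,
\]
which satisfies the equation in distributions. With $\rho=|\phi|^2$, the quasi-linear term is read as $\dv(\phi\ell'(\rho)\nabla\ell(\rho))-\nabla(\phi\ell'(\rho))\cdot\nabla\ell(\rho)$, so that only ordinary products of functions occur. Let
\[
Y=L^2(\R^N)\cap\bigcap_{\beta<1}C^\beta(\R^N).
\]
A weak solution is \emph{conservative} on $J$ if it belongs to $C(J;X)\cap C(J;Y)$ and its mass and energy are constant. A datum is \emph{wild} on $J$ if it has a sequence of conservative solutions on $J$ whose restrictions to $[0,T_0]$ form an infinite set for every $T_0>0$. Finally, a \emph{regular solution} is a nonzero solution $\psi$ such that $\psi$ and $f(|\psi|^2)$ are smooth functions of time with values in the Schwartz space $\Sc$. Our main result is the following.

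\begin{theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{itemize}
\item[i)] The data which are wild on some interval $[0,T]$, $T>0$, are dense in $X$.
\item[ii)] Let $\psi$ be a regular solution on an open interval containing $[0,T]$, and let $\eta>0$. There is a datum which is wild on $[0,T]$, with solutions satisfying $d(\phi(t),\psi(t))\le\eta$ on $[0,T]$. If $\ell(s)=s$ and $f(s)=s^{(p-1)/2}$, this applies for every $T$ to the standing wave generated by any ground state.
\item[iii)] If $0\le f(s)\le Cs$ near $s=0$, there are data arbitrarily close to $0$ in $X$ which are wild on $[0,\infty)$.
\end{itemize}
\end{theorem}

Assertion ii) holds both where \cite{CJS} obtains orbital stability and where it obtains instability by blow-up. Assertion iii) includes all focusing powers $p\ge3$.

Next, if the energy is allowed to vary, all Schwartz data have global solutions, without any growth condition on $f$.

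\begin{theorem}\label{global}
Every $a_0\in\Sc\setminus\{0\}$ has infinitely many weak solutions on $[0,\infty)$. They belong to $C([0,\infty);Y)$, conserve the mass, and tend to $a_0$ in $X$ as $t\to0$.
\end{theorem}

Conservative solutions can in fact imitate the motion in an arbitrary external potential.

\begin{theorem}\label{hprinciple}
Let $U\in C^\infty(\R;\Sc)$ be real, let $\psi\in C^\infty(\R;\Sc)$ be a nonzero solution of $i\psi_t+\Delta\psi=U\psi$, and let $T>0$. For some $\lambda>0$, the function $e^{-i\lambda t}\psi$ is a limit in $C([0,T];Y)$ of conservative solutions of \eqref{eq}.
\end{theorem}

On the other hand, our notion of solution is consistent with the classical one.

\begin{theorem}\label{weakstrong}
Let $f\in C^\infty([0,\infty))$, let $k>\frac N2+1$ be an integer, and let $\psi\in L^\infty(0,T;H^{k+2})$ solve \eqref{eq}. If $\phi$ is a weak solution on $[0,T]$ with the same datum, and if $\|\phi(t)\|_2\le\|a_0\|_2$ and $\E(\phi(t))\le\E(a_0)$ for a.e.\ $t$, then $\phi=\psi$.
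\end{theorem}

The solutions of \cite[Theorem 1.1]{CJS} have this regularity. So, for smooth $f$, the data treated there are not wild, and ``dense'' cannot be improved to ``all'' in Theorem~\ref{main}. We do not prove existence for an arbitrary $a_0\in X$; see Remark~\ref{open}.

The proofs rest on the following mechanism. Short waves on a background of density $\rho$ have frequency $c(\rho)|\xi|^2$. We set
\begin{equation}\label{cm}
c(s)=\sqrt{1+2s\ell'(s)^2},\qquad m(s)=\frac{c(s)}{2c'(s)}>0;
\end{equation}
for $\ell(s)=s$ one has $m(s)=\frac12+s$. Since $c$ depends on $\rho$, waves with energy density $m(\rho)V$ act on the background as a repulsive potential $V$. Mean forces of this kind are classical in modulation theory \cite{Wh}. We start from a solution of the equation with an extra potential $V>0$ and replace this potential, step by step, by actual waves. Creating and absorbing the waves requires a force which is linear in their amplitude, while their effect is quadratic. This force becomes small in $L^1$ if the waves are concentrated in thin pulses. Only errors of the form $V\phi$ with $V\ge0$ can be corrected in this way. We must therefore keep the error positive, and keep the continuity equation exact at each step, also across the zeros of $\phi$.

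The use of subsolutions and of a prescribed energy comes from De Lellis and Sz\'ekelyhidi \cite{DLS}. For the Euler equations, the counterparts of Theorems~\ref{main}\,i) and~\ref{global} are in \cite{SW} and \cite{Wi}, and our two-stage construction of wild data follows \cite{DLS,DS}. Concentration as a way of reducing linear errors is due to Buckmaster and Vicol \cite{BV}. Our pulses and their corrector are modelled on the intermittent jets of \cite{BCV}.

For dispersive equations, non-uniqueness was obtained by Christ \cite{Ch}, and recently by convex integration for generalized KdV \cite{GMPR} and cubic NLS \cite{Pe}; see also \cite{QZ} for a wave equation. Those solutions lie below the energy space, and the nonlinearity is defined through a Fourier expansion. Indeed, \cite{GMPR,Pe} identify the dispersive term as an obstruction to schemes with an $L^1$ error. We avoid it by using waves which satisfy the variable dispersion relation. The closest result in the hydrodynamic setting is \cite{DFM}, which we discuss in Remark~\ref{EK}.

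\medskip
\begin{center}\textbf{Notations.}\end{center}
\begin{enumerate}
\item $\|\cdot\|_p$ is the norm of $L^p(\R^N)$. Integrals with no domain are over $\R^N$.
\item $\|u\|_{(k)}=\sum_{|\alpha|+|\alpha'|\le k}\|x^\alpha\partial^{\alpha'}u\|_2$. These norms define the topology of $\Sc$.
\item $\|u\|_{Y_\beta}=\|u\|_2+\|u\|_\infty+\sup_{0<|x-x'|\le1}|u(x)-u(x')|/|x-x'|^\beta$. Convergence in $C(J;Y)$ means locally uniform convergence in each of these norms.
\item $g$ is a smooth, radially non-increasing function with $g=1$ for $|x|\le1$ and $g=|x|^{-N-1}$ for $|x|\ge2$. We set $g_R(x)=g(x/R)$, so that $g_R\ge g$ for $R\ge1$.
\item $\kappa\in\Sc$ is non-negative, $\int\kappa=1$, $\hat\kappa$ has compact support, and $\kappa_n(x)=n^N\kappa(nx)$.
\item $G(u)=\ell'(|u|^2)\Delta\ell(|u|^2)+f(|u|^2)$, so that \eqref{eq} reads $i\phi_t+\Delta\phi+G(\phi)\phi=0$.
\end{enumerate}

\begin{center}\textbf{Organization of the paper.}\end{center}
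Section~\ref{sec:sub} introduces subsolutions. Section~\ref{sec:wave} constructs the waves, and Section~\ref{sec:iter} carries out the iteration. Theorems~\ref{main}--\ref{hprinciple} are proved in Section~\ref{sec:proofs} and Theorem~\ref{weakstrong} in Section~\ref{sec:ws}.

\section{Subsolutions}\label{sec:sub}

Fix $k_0$ such that $\sum_{|\alpha|\le2}|\partial^\alpha u|\le C\|u\|_{(k_0)}\,g^{1/\gamma}$ for all $u\in\Sc$. Then $|G(u)|\le Cg$ uniformly on sets bounded in $\|\cdot\|_{(k_0)}$. Moreover, if $\|u\|_\infty\le B$ and $\|u-v\|_{(k_0)}\le1$, then
\begin{equation}\label{Glip}
|G(u)-G(v)|\le C_B\,(1+\|u\|_{(k_0)})^2\,\|u-v\|_{(k_0)}^\gamma\; g .
\end{equation}
It is essential that the next estimate is polynomial in the potential.

\begin{lemma}\label{linear}
Let $I\ni t_0$ be a compact interval, and let $W$ be real with $\int_I\|W(t)\|_{C^k}dt<\infty$ for all $k$. If $w(t_0)\in\Sc$ and $Z\in C(I;\Sc)$, the equation $iw_t+\Delta w=Ww+Z$ has a unique solution in $C(I;\Sc)$, and
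\[
\sup_I\|w\|_{(k)}\le C(k,N,|I|)\Big(1+\int_I\|\nabla W\|_{C^k}dt\Big)^k\Big(\|w(t_0)\|_{(k)}+\int_I\|Z\|_{(k)}dt\Big).
\]
\end{lemma}

\begin{proof}
Existence follows from Duhamel's formula, and the case $k=0$ is the usual $L^2$ estimate. Apply $x^\alpha\partial^{\alpha'}$ to the equation. The commutator with $\Delta$ lowers $|\alpha|$ and does not increase $|\alpha|+|\alpha'|$. The commutator with $W$ lowers $|\alpha|+|\alpha'|$ and involves only derivatives of $W$. We conclude by induction on $|\alpha|+|\alpha'|$ and, at each order, on $|\alpha|$.
\end{proof}

\begin{definition}
A \emph{potential} on an interval $I$ is a real smooth function $W$ on $I\times\R^N$ with $|\partial_t^j\partial_x^\alpha W|\le C_{j,\alpha}\,g$, locally uniformly in $t$. To a nonzero solution $\psi\in C^\infty(I;\Sc)$ of
\begin{equation}\label{lin}
i\psi_t+\Delta\psi=W\psi
\end{equation}
we associate its \emph{defect} and its \emph{total energy},
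\[
V=W+G(\psi),\qquad \Hc(t)=\E(\psi(t))+\int m(|\psi|^2)\,V .
\]
We call $(\psi,W)$ a \emph{subsolution} if, on each compact subinterval, $V\ge vg$ for some $v>0$. We call it \emph{analytic} if the spatial Fourier transform of $W$ has compact support, locally uniformly in $t$, and $e^{|D|}\psi(t)\in L^2$ for some $t$.
\end{definition}

Thus a subsolution conserves the mass and satisfies
\begin{equation}\label{relaxed}
i\psi_t+\Delta\psi+G(\psi)\psi=V\psi .
\end{equation}
In the analytic case, multiplication by $W$ is bounded for the norm $\|e^{|D|}\cdot\|_2$, because $\hat W$ is bounded and compactly supported. By Duhamel's formula, $e^{|D|}\psi(t)\in L^2$ for all $t$. Hence $\psi(t)$ is real analytic and nonzero, and \emph{its zero set has measure zero for every $t$}.

\begin{lemma}\label{perturb}
Let $\psi\neq0$ solve \eqref{lin} on a compact interval $I\ni t_0$.
\begin{enumerate}
\item Let $\psi_n$ solve \eqref{lin} with potentials $W_n$. Assume that $\psi_n(t_0)\to\psi(t_0)$ in $\Sc$ and that $\sup|\partial_x^\alpha(W_n-W)|/g\to0$ for all $\alpha$. Then $\psi_n\to\psi$ in $C(I;\Sc)$, $\sup|V_n-V|/g\to0$, and $\Hc_n\to\Hc$ uniformly.
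\item Let $\lambda\in C^\infty(I)$, and let $\psi_R$ solve \eqref{lin} with potential $W+\lambda(t)g_R$ and $\psi_R(t_0)=\psi(t_0)$. For all $k$ and $M$, and for $R$ large,
\[
\big\|\psi_R-e^{-i\int_{t_0}^t\lambda}\psi\big\|_{(k)}\le CR^{-M},\qquad |V_R-V-\lambda g_R|\le CR^{-M}g,
\]
uniformly for $\lambda$ bounded in $C(I)$.
\item If in {\rm(2)} we take $\lambda=\mu(t)/(m(0)\int g_R)$ with $\mu\in C^\infty(I)$ fixed, then $\psi_R\to\psi$ in $C(I;\Sc)$ and $\Hc_R\to\Hc+\mu$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (1) follows from Lemma~\ref{linear} and \eqref{Glip}. In (2), the difference solves the equation with potential $W+\lambda g_R$ and source $\lambda(g_R-1)e^{-i\int\lambda}\psi$. This source is supported in $|x|\ge R$, so it is $O(R^{-M})$ in $\Sc$ for all $M$. We apply Lemma~\ref{linear} and \eqref{Glip}, noting that $G$ is invariant under constant phases. For (3), observe that $\lambda=O(R^{-N})$ and that $\int|m(|\psi_R|^2)-m(0)|$ is bounded.
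\end{proof}

Point (1) applies to $W_n=W*\kappa_n$, since $g(x-x')\le C\langle x'\rangle^{N+1}g(x)$. Therefore, on a compact interval, every subsolution is a limit of analytic ones in the sense of (1). Similarly, if a subsolution $(\tilde\psi,\tilde W)$ has the same value at $t_0$ as an analytic one $(\psi,W)$, we can make it analytic at an arbitrarily small cost by replacing $\tilde W$ with $W+(\tilde W-W)*\kappa_n$. We call this operation \emph{smoothing}. It does not change $\tilde W$ at the times where $\tilde W=W$.

Strong convergence will come from the energy, through the following lemma.

\begin{lemma}\label{energy}
Let $\mathcal C\subset H^1$ be compact and let $B,\delta>0$. There is $\sigma>0$ such that, if $u\in\mathcal C$, $v\in H^1$, $\|u\|_\infty\le B$, $\E(v)\le B$ and $\|v-u\|_2+\|v-u\|_\infty\le\sigma$, then
\[
\tfrac12\|\nabla(v-u)\|_2^2\le\E(v)-\E(u)+\delta .
\]
\end{lemma}

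\begin{proof}
Identify $\mathbb C$ with $\R^2$ and put $\mathcal A(u)={\rm Id}+2\ell'(|u|^2)^2\,u\otimes u\ge{\rm Id}$. Then
\begin{equation}\label{Aform}
\E(v)=\frac12\int\mathcal A(v)\nabla v\cdot\nabla v-\frac12\int F(|v|^2).
\end{equation}
For $\sigma\le1$ the functions $v$ are bounded in $H^1$. Replacing $\mathcal A(v)$ by $\mathcal A(u)$ and $F(|v|^2)$ by $F(|u|^2)$ costs $O(\sigma)$. Now expand the quadratic form around $\nabla u$. The cross term $\int\mathcal A(u)\nabla u\cdot\nabla(v-u)$ tends to $0$ with $\sigma$, uniformly, because $\nabla(v-u)\rightharpoonup0$ and $\mathcal A(u)\nabla u$ stays in a compact subset of $L^2$.
\end{proof}

We also note that, for functions bounded by $B$,
\begin{equation}\label{dist}
d(u,v)\le C_B\big(\|u-v\|_{H^1}+\|u-v\|_\infty\|\nabla u\|_2\big).
\end{equation}
By truncation of the modulus and mollification, $\Sc$ is dense in $X$.

\section{Wave trains and their mean force}\label{sec:wave}

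This section is devoted to the following result, which converts a part $b$ of the defect into energy.

\begin{proposition}\label{wave}
Let $(\psi,W)$ be a subsolution on $I=[t_0,t_1]$ and put $\rho=|\psi|^2$. Let $b$ be continuous, with compact support in $\Omega=\{(t,x):\ t_0<t<t_1,\ \psi(t,x)\ne0\}$, and assume that $0\le b<V$. For any $\delta>0$, $\beta<1$ and $k\in\N$, there is a subsolution $(\tilde\psi,\tilde W)$ on $I$ such that
\begin{equation}\label{close}
\begin{gathered}
\tilde W=W\ \text{ for $t$ near $t_0$ and $t_1$},\qquad\tilde\psi(t_0)=\psi(t_0),\\
\|\tilde\psi(t_1)-\psi(t_1)\|_{(k)}\le\delta,\qquad\sup_I\|\tilde\psi-\psi\|_{Y_\beta}\le\delta,
\end{gathered}
\end{equation}
and, for all $t\in I$,
\begin{equation}\label{convert}
\|\tilde V-(V-b)\|_1\le\delta,\qquad\Big|\E(\tilde\psi)-\E(\psi)-\int m(\rho)\,b\Big|\le\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $K(s)=\frac1{2s}+\ell'(s)^2$, so that $c(s)^2=2sK(s)$. Wherever $\Phi=\sqrt n\,e^{i\theta}\neq0$, we have
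\begin{equation}\label{madelung}
\begin{split}
\frac{i\Phi_t+\Delta\Phi}{\Phi}+G(\Phi)={}&\frac i{2n}\big(n_t+2\dv(n\nabla\theta)\big)\\
&-\theta_t-|\nabla\theta|^2+K(n)\Delta n+\tfrac12K'(n)|\nabla n|^2+f(n),
\end{split}
\end{equation}
and the energy density is $\frac12n|\nabla\theta|^2+\frac14K(n)|\nabla n|^2-\frac12F(n)$. Below, $c,m,K,K'$ without argument are evaluated at $\rho$. We divide the proof into five steps.

\smallskip\noindent{\bf Step I (the phase).}
The function $c(\rho)$ is smooth and positive on $I\times\R^N$. Consider the eikonal equation
\begin{equation}\label{eik}
q:=|\nabla S|^2=1/c ,
\end{equation}
in which $t$ is a parameter. For each $x_0$, the method of characteristics, with $S=0$ on a hyperplane through $x_0$, gives a smooth solution near $I\times\{x_0\}$. Take a sufficiently fine grid. We obtain a finite union $O$ of disjoint open cubes, whose closure contains the spatial projection of $\operatorname{supp}b$, and a smooth solution $S$ on $I\times O$.

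Cut $\sqrt b$ off near the faces of the cubes and mollify it. This changes $b$ arbitrarily little in $C(I;L^1)$ and preserves $b<V$. We may therefore assume that
\[
b=\frac{\rho q}{2m}A^2,\qquad A\in C_c^\infty\big(\Omega\cap(I\times O)\big).
\]
Fix a compact set $Q\subset\Omega\cap(I\times O)$ containing $\operatorname{supp}A$ in its interior. Put $\nu=\rho K'/K$. We shall use the identities
\begin{equation}\label{ids}
2\rho Kq^2=1,\qquad 2\rho Kq=c,\qquad 1+\nu=\rho/m .
\end{equation}

\smallskip\noindent{\bf Step II (formal solution of the continuity equation).}
A \emph{profile} is a real smooth function of $(t,x,\tau,y)$ which is $P$-periodic in $\tau$, $2\pi$-periodic in $y$, and vanishes for $(t,x)\notin Q$. The period $P$ is chosen in Step IV. Profiles will be evaluated at
\begin{equation}\label{fast}
\tau=t/\eps,\qquad y=S(t,x)/\eps-t/\eps^2 ,
\end{equation}
so that $\partial_t$ and $\nabla$ act on them as
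\[
D_t=\partial_t+\eps^{-1}(\partial_\tau+S_t\partial_y)-\eps^{-2}\partial_y,\qquad D=\nabla+\eps^{-1}\nabla S\,\partial_y .
\]
We write $\langle Z\rangle$ for the mean in $(\tau,y)$, $Z^\flat$ for the mean in $y$, and $Z^\sharp=Z-Z^\flat$.

Let $\vt=\eps\vt_1+\eps^2\vt_2$, where $\vt_1,\vt_2$ are given profiles of mean zero. We look for formal series
\[
\Psi=\psi+\sum_{j\ge1}\eps^j\psi_j(t,x),\qquad r=\sum_{j\ge1}\eps^jr_j ,
\]
where $\psi_j\in C^\infty(I;\Sc)$, $\psi_j(t_0)=0$, and the $r_j$ are profiles of mean zero. Near $Q$ put $\varrho=|\Psi|^2$ and $\mathsf u=\Im(\nabla\Psi/\Psi)$. We require
\begin{align}
i\Psi_t+\Delta\Psi-W\Psi&=-i\,\dv\langle rD\vt\rangle/\overline\Psi,\label{slow}\\
D_tr+2D\cdot\big(r\mathsf u+(\varrho+r)D\vt\big)&=2\dv\langle rD\vt\rangle .\label{osc}
\end{align}
The right side of \eqref{slow} is supported in $Q$, where $\psi\ne0$. Equation \eqref{slow} gives $\varrho_t+2\dv(\varrho\mathsf u)=-2\dv\langle rD\vt\rangle$. Adding \eqref{osc}, we see that
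\begin{equation}\label{Phi}
\Phi=\Psi\,(1+r/\varrho)^{1/2}e^{i\vt}
\end{equation}
satisfies the continuity equation to all orders: the imaginary part of \eqref{madelung} vanishes formally.

Equation \eqref{osc} is equivalent to the pair
\begin{align}
\partial_yr^\sharp&=\eps(\partial_\tau+S_t\partial_y+\eps\partial_t)r^\sharp+2\big[\eps D\cdot\big(\eps r\mathsf u+(\varrho+r)\,\eps D\vt\big)\big]^\sharp,\label{sharp}\\
\partial_\tau r^\flat&=-\eps\partial_tr^\flat-2\eps\dv\big[r^\flat\mathsf u+\varrho\nabla\vt^\flat+(rD\vt)^\flat-\langle rD\vt\rangle\big].\label{flat}
\end{align}
Neither $\eps D$ nor $D\vt$ contains negative powers of $\eps$. Hence the coefficients of $\eps^j$ on the right involve only $r_l$ and $\psi_l$ with $l<j$. They have mean zero in $y$ and in $\tau$ respectively, so they determine $r_j$. The coefficient of $\eps^j$ in \eqref{slow} is then a linear Schr\"odinger equation for $\psi_j$, with a known source in $C_c^\infty$. Thus both series exist, and
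\[
r_1=2\rho q\,\partial_y\vt_1 .
\]

\smallskip\noindent{\bf Step III (the change in the defect).}
Let $\chi\ge0$ be a smooth $P$-periodic function whose square has mean $1$. We always evaluate it at $S/2-\tau$. Put $a=A\chi$. By \eqref{eik}, the pulses $\chi$ travel at the group velocity:
\begin{equation}\label{transport}
\partial_\tau a+2c\,\nabla S\cdot\nabla a=2c\,\chi\,\nabla S\cdot\nabla A .
\end{equation}
With a profile $z(t,x,\tau)$ of mean zero to be chosen later, we take
\[
\vt_1=a\sin y+z,\qquad\vt_2=-\tfrac14(3+\nu)\,qa^2\sin2y .
\]
Then $r_1=2\rho qa\cos y$, and the coefficient of $\eps$ in $\langle rD\vt\rangle$ is $\rho qA^2\nabla S$. In particular, \emph{$\psi_1$ does not depend on $\chi$, $P$ or $z$}.

Let $\mathcal Q(n)=K(n)D\cdot Dn+\frac12K'(n)|Dn|^2+f(n)$. The real parts of \eqref{madelung} for $\Phi$ and for $\Psi$ differ by
\[
-D_t\vt-2\mathsf u\cdot D\vt-|D\vt|^2+\mathcal Q(\varrho+r)-\mathcal Q(\varrho)=\eps^{-1}B_{-1}+B_0+O(\eps).
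\]
By \eqref{ids},
\[
B_{-1}=\partial_y\vt_1+Kq\,\partial_y^2r_1=(\partial_y+\partial_y^3)\vt_1=0 .
\]
To compute $B_0$, denote by $\mathcal L$ any term of the form $\chi\,(h_1\sin y+h_2\cos y)$, where $h_1,h_2$ are smooth functions of $(t,x)$, supported in $\operatorname{supp}A$ and \emph{independent of $\chi$, $P$ and $z$}. The terms linear in $a$ in which $a$ is not differentiated are of this type. They include those containing $S_t$, $\mathsf u$, $\Delta S$, $\nabla\rho$, $\nabla q$ or $\psi_1$. We find
\begin{align*}
B_0={}&\partial_y\vt_2-\partial_\tau\vt_1-q(\partial_y\vt_1)^2+Kq\,\partial_y^2r_2+2K\nabla S\cdot\nabla\partial_yr_1\\
&+K'q\big(r_1\partial_y^2r_1+\tfrac12(\partial_yr_1)^2\big)+\mathcal L ,
\end{align*}
while the coefficient of $\eps^2$ in \eqref{sharp} gives
\[
\partial_yr_2=\partial_\tau r_1+2\rho q\,\partial_y^2\vt_2+2q\,\partial_y(r_1\partial_y\vt_1)+4\rho\,\nabla S\cdot\nabla\partial_y\vt_1+\mathcal L .
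\]
Substituting and using \eqref{ids}, we obtain
\begin{align*}
B_0={}&(\partial_y+\partial_y^3)\vt_2-\partial_\tau z-2\big(\partial_\tau a+2c\nabla S\cdot\nabla a\big)\sin y\\
&+qa^2\big(-\cos^2y-4\cos2y-2\nu\cos^2y+\nu\sin^2y\big)+\mathcal L .
\end{align*}
The last bracket equals $-\frac12(1+\nu)-\frac32(3+\nu)\cos2y$. Since $(\partial_y+\partial_y^3)\sin2y=-6\cos2y$, our choice of $\vt_2$ cancels the second harmonic. Also $\frac12(1+\nu)qa^2=b\chi^2$ by \eqref{ids}. In view of \eqref{transport}, we arrive at
\begin{equation}\label{B0}
B_0=-b\chi^2-\partial_\tau z+\chi\,(h_1\sin y+h_2\cos y),
\end{equation}
with $h_1,h_2$ as above.

\smallskip\noindent{\bf Step IV (choice of the pulses).}
Fix a smooth function $h(t,x)\ge|h_1|+|h_2|$ supported in $Q$. Let $\bar\chi$ be the mean of $\chi$, and define $z$ by
\[
\partial_\tau z=b(1-\chi^2)+h(\bar\chi-\chi).
\]
Then \eqref{B0} becomes $B_0=-b-h\bar\chi+\chi(h+h_1\sin y+h_2\cos y)$. Therefore
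\begin{equation}\label{B0bound}
-h\bar\chi\le B_0+b\le2h\chi .
\end{equation}
Choose $v>0$ with $V-b\ge vg$. Take $\chi=\chi_0(\cdot/P)$, where $\chi_0\ge0$ is $1$-periodic and $\int_0^1\chi_0^2=1$. We choose $\chi_0$ so concentrated that $\bar\chi=\int_0^1\chi_0$ satisfies
\[
h\bar\chi\le vg/2,\qquad\bar\chi\sup_I\|h\|_1\le\delta/8 .
\]
This is possible because $h$ does not depend on $\chi$. Since $\nabla S\ne0$, one integration by parts shows that, as $P\to0$,
\[
\int h\chi\,dx\to\bar\chi\int h\,dx,\qquad\int mb\chi^2\,dx\to\int mb\,dx,
\]
uniformly in $(t,\tau)$. We fix $P$ so that both errors are at most $\delta/8$. From now on only $\eps$ varies.

\smallskip\noindent{\bf Step V (an exact subsolution).}
Truncate the two series at a large order $M$, and let $\Psi_\eps$ be the truncation of $\Psi$. Define $\Phi_\eps$ by \eqref{Phi} and \eqref{fast}. For small $\eps$ it does not vanish near $Q$. Outside $Q$ it equals $\Psi_\eps$ and solves \eqref{lin} exactly. Hence we obtain a potential by setting
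\[
\tilde W=\Re\frac{(i\partial_t+\Delta)\Phi_\eps}{\Phi_\eps}\ \text{ near }Q,\qquad\tilde W=W\ \text{ outside }Q .
\]
It satisfies $\|\nabla\tilde W\|_{C^j}\le C_j\eps^{-j-2}$. By Step II, the residual $Z=(i\partial_t+\Delta-\tilde W)\Phi_\eps$ is supported in $Q$ and $\|Z\|_{(j)}\le C_j\eps^{M-1-j}$. By Step III and \eqref{Glip},
\[
\tilde W+G(\Phi_\eps)=W+G(\Psi_\eps)+B_0+O(\eps)g=V+B_0+O(\eps^\gamma)g .
\]
Let $\tilde\psi$ solve \eqref{lin} with potential $\tilde W$ and $\tilde\psi(t_0)=\psi(t_0)=\Phi_\eps(t_0)$. Lemma~\ref{linear}, with $j=\max(k,k_0)$, gives
\[
\sup_I\|\tilde\psi-\Phi_\eps\|_{(j)}\le C\eps^{M-1-j-j(j+2)} .
\]
Moreover $\|\Phi_\eps\|_\infty\le C$ and $\|\Phi_\eps\|_{(k_0)}\le C\eps^{-k_0}$. If $M$ is large enough, \eqref{Glip} therefore yields
\[
\tilde V=V+B_0+O(\eps^\gamma)g .
\]
By \eqref{B0bound} and Step IV, for small $\eps$ we have $\tilde V\ge vg/4$ and the first inequality in \eqref{convert}.

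Next, $\Phi_\eps-\psi$ is $O(\eps)$ in $L^2\cap L^\infty$ and has bounded gradient, so it is $O(\eps^{1-\beta})$ in $Y_\beta$. At time $t_1$ it is $O(\eps)$ in $\Sc$. This gives \eqref{close}.

Finally, up to $O(\eps)$, the gradients of the phase and of the density of $\Phi_\eps$ differ from those of $\psi$ by $a\nabla S\cos y$ and $-2\rho qa\nabla S\sin y$. In the energy, the terms linear in $\cos y$ or $\sin y$ have integral $O(\eps)$, by integration by parts in $x$. The quadratic terms are
\[
\tfrac12\rho qa^2\cos^2y+K\rho^2q^3a^2\sin^2y=\tfrac12\rho qa^2=mb\chi^2 .
\]
Together with Step IV, this gives the second inequality in \eqref{convert}.
\end{proof}

\section{From subsolutions to solutions}\label{sec:iter}

We begin with one step of the iteration.

\begin{proposition}\label{step}
Let $(\psi,W)$ be a subsolution on $I=[t_0,t_1]$, and let $E\in C(I)$ satisfy $\Hc<E$. Let $J\subset(t_0,t_1)$ be a compact interval, and let $\delta>0$, $\beta<1$, $k\in\N$. There is a subsolution $(\tilde\psi,\tilde W)$ satisfying \eqref{close} and
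\[
\tilde\Hc<E\ \text{ on }I,\qquad\|\tilde V\tilde\psi\|_1\le\delta\ \text{ on }J .
\]
If $(\psi,W)$ is analytic, we can take $(\tilde\psi,\tilde W)$ analytic, with $E-\E(\tilde\psi)\le\delta$ on $J$. The same holds with the roles of $t_0$ and $t_1$ exchanged.
\end{proposition}

\begin{proof}
Let $\xi\in C_c((t_0,t_1))$ satisfy $0\le\xi\le1$ and $\xi=1$ on $J$. Let $\zeta$ be continuous and non-decreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $0<\sigma<1$ put
\[
b=(1-\sigma)\,\xi(t)\,\zeta(|\psi|/\sigma)\,V .
\]
Then $\|(V-b)\psi\|_1\le C\sigma$ on $J$. Fix $\sigma$ small and apply Proposition~\ref{wave} with a much smaller tolerance. By \eqref{close} and \eqref{convert}, $\tilde\Hc-\Hc$ is uniformly as small as we wish. The first assertion follows.

In the analytic case we first raise the total energy. Choose $\mu\in C_c^\infty((t_0,t_1))$ with $0\le\mu<E-\Hc$ on $I$ and $\mu>E-\Hc-\delta/4$ on $J$. By Lemma~\ref{perturb}\,(3) and smoothing, we may assume that $E-\Hc<\delta/2$ on $J$. Now define $b$ as above. The zero set of $\psi(t)$ is null, so $\|V-b\|_1$ decreases to $0$ as $\sigma\downarrow0$ for each $t\in J$. By Dini's theorem the convergence is uniform on $J$. Hence we can arrange that
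\[
E-\E(\tilde\psi)=E-\tilde\Hc+\int m(|\tilde\psi|^2)\tilde V<\delta\quad\text{on }J .
\]
A last smoothing makes $(\tilde\psi,\tilde W)$ analytic. To exchange $t_0$ and $t_1$, use the symmetry $(\psi,W)\mapsto(\overline\psi(-t),W(-t))$.
\end{proof}

\begin{definition}
Let $0<T\le\infty$ and $E\in C([0,T))$. A subsolution on $(0,T)$ is \emph{$E$-admissible} if
\begin{itemize}
\item[(A1)] $\Hc<E$ on $(0,T)$;
\item[(A2)] $\psi$ extends to $C([0,T);Y)$, with $\psi(0)\in H^1$ and $\E(\psi(0))=E(0)$;
\item[(A3)] for some $t_*\in(0,T)$ and some neighbourhood $\mathcal U$ of $\psi(t_*)$ in $\Sc$, every solution of \eqref{lin} with potential $W$ and value in $\mathcal U$ at $t_*$ is a subsolution with $\Hc<E$ on $[t_*,T)$.
\end{itemize}
\end{definition}

By Lemma~\ref{perturb}\,(1), given (A1), condition (A3) holds for every $t_*$ if it holds for one. It is automatic if $T<\infty$ and the subsolution extends to time $T$ with $\Hc<E$. By Lemma~\ref{energy}, conditions (A1) and (A2) imply that $\psi\in C([0,T);H^1)$.

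\begin{theorem}\label{relax}
Let $(\psi,W)$ be $E$-admissible. There are weak solutions $\phi_j$ on $[0,T)$, with datum $\psi(0)$, such that $\phi_j\to\psi$ in $C([0,T);Y)$. They conserve the mass, satisfy $\E(\phi_j)\le E$, and are continuous in $X$ at $t=0$. Their restrictions to any $[0,T_0]$ form an infinite set. If $(\psi,W)$ is analytic, then $\phi_j\in C([0,T);X)$ and $\E(\phi_j(t))=E(t)$ for all $t$.
\end{theorem}

\begin{proof}
Let $T_n\uparrow T$ and $J_n=[1/n,T_n]$. Fix a large $j$ and put $\psi_j=\psi$. For $n>j$, apply Proposition~\ref{step} to $\psi_{n-1}$ with $J=J_n$, on an interval $[t_0,t_1]\subset(0,T)$. Keep $\psi_{n-1}$ for $t\le t_0$. For $t\ge t_1$, keep the potential and solve \eqref{lin}. By \eqref{close} and (A3), if $k$ is large and the tolerance is small, the resulting $\psi_n$ is again $E$-admissible. For any prescribed $\delta_n>0$ we thus obtain
\[
\sup_{[0,T_n]}\|\psi_n-\psi_{n-1}\|_{Y_{1-1/n}}\le\delta_n,\qquad\sup_{J_n}\|V_n\psi_n\|_1\le\delta_n .
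\]
In the analytic case we also have $E-\E(\psi_n)\le\delta_n$ on $J_n$.

Let $\sigma_l\le1$ be given by Lemma~\ref{energy} for the compact set $\psi_l([0,T_l])$, for $\delta=1/l$, and for a bound $B$ on $\|\psi_l\|_\infty$ and $E$ over $[0,T_l]$. Choose $\delta_n=2^{-n}\min_{j\le l<n}\sigma_l$. Then $\psi_n$ converges in $C([0,T);Y)$ to a function $\phi_j$, and
\begin{equation}\label{cauchy}
\tfrac12\|\nabla(\psi_n-\psi_l)(t)\|_2^2\le\E(\psi_n(t))-\E(\psi_l(t))+1/l\qquad(n>l,\ t\le T_l).
\end{equation}
Fix $t$. The sequence $\E(\psi_n(t))$ is bounded, and \eqref{cauchy} shows that its lower limit is not smaller than its upper limit. So it converges. By \eqref{cauchy} again, $\psi_n(t)\to\phi_j(t)$ in $H^1$. Since $\E(\psi_n)\le E$, the $H^1\cap L^\infty$ norms are locally bounded in time, uniformly in $n$. By dominated convergence we can pass to the limit in \eqref{relaxed}. Thus $\phi_j$ is a weak solution with constant mass and $\E(\phi_j)\le E$. In the analytic case $\E(\phi_j)=E$.

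At any time where $\E(\phi_j(t))=E(t)$, in particular at $t=0$, continuity in $X$ follows from Lemma~\ref{energy} and \eqref{dist}. Moreover $\sup_{[0,T_j]}\|\phi_j-\psi\|_{Y_{1-1/j}}\le2^{-j}$, so $\phi_j\to\psi$. If the restrictions to $[0,T_0]$ were finite in number, one of them would equal $\psi$. This is impossible by \eqref{relaxed}, since $V\psi\not\equiv0$.
\end{proof}

To obtain a constant energy we have to modify the datum. This is done by a first iteration, run backwards in time.

\begin{proposition}\label{wild}
Let $E$ be a constant and let $t_-<0$.
\begin{enumerate}
\item Let $(\psi,W)$ be a subsolution on $[t_-,T']$ with $\Hc<E$, and let $0<T<T'$. Every neighbourhood of $\psi$ in $C([0,T];Y)$ contains a sequence of conservative solutions of energy $E$, with a common datum, whose restrictions to any $[0,T_0]$ form an infinite set. In particular this datum is wild on $[0,T]$.
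\item The same holds on $[0,\infty)$ for an analytic subsolution on $[t_-,\infty)$ which satisfies $\Hc<E$ and {\rm(A3)}.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), Lemma~\ref{perturb}\,(1) allows us to assume that the subsolution is analytic, and (A3) holds on $(0,T')$. In case (2) put $T'=\infty$.

Let $s_n=2^{-n}\min(T',1)$ and $\psi_0=\psi$. For $n\ge1$, apply Proposition~\ref{step} to $\psi_{n-1}$ on $[t_-,s_n]$, with $J=[0,s_{n+1}]$ and with the value at the \emph{right} endpoint fixed. Keep $\psi_{n-1}$ for $t\ge s_n$. Choose the tolerances as in the previous proof, and as small as we wish. Then $\psi_n$ converges in $C([0,T');Y)$ to a function $\psi_\infty$ arbitrarily close to $\psi$. As in \eqref{cauchy}, $\psi_n(0)$ converges in $H^1$, and so $\E(\psi_\infty(0))=E$.

For $t\ge s_{n+1}$ we have $\psi_\infty=\psi_n$, and the potentials no longer change. Hence $\psi_\infty$ is an analytic $E$-admissible subsolution on $(0,T')$. We apply Theorem~\ref{relax} and discard finitely many of the $\phi_j$.
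\end{proof}

\section{Non-uniqueness and global existence}\label{sec:proofs}

\noindent{\it Proof of Theorem~\ref{main}.}
We treat the three assertions in turn.

\smallskip\noindent$\bullet$ Assertion i).
Let $a\in\Sc\setminus\{0\}$ and $0<\eta<1$. The function $G(a)$ is continuous and rapidly decreasing, so there is a real $W_0\in C_c^\infty(\R^N)$ with $|W_0+G(a)|\le\eta g$. Solve \eqref{lin} with $W=W_0+2\eta g$ and $\psi(0)=a$. By \eqref{Glip}, on a short interval around $0$,
\[
\eta g/2\le V\le4\eta g,\qquad\Hc<E:=\E(a)+C\eta,
\]
where $C$ does not depend on $\eta$. Proposition~\ref{wild} gives wild data $a_0$ of energy $E$, arbitrarily close to $a$ in $Y$. By Lemma~\ref{energy} and \eqref{dist}, they can be chosen with $d(a_0,a)\le C'\sqrt\eta$. Since $\Sc\setminus\{0\}$ is dense in $X$, this proves i).

\smallskip\noindent$\bullet$ Assertion ii).
The regular solution $\psi$ solves \eqref{lin} with the potential $W=-G(\psi)$. Its defect is zero and its energy is a constant $E_0$. Let $\mu>0$ be a constant. Apply Lemma~\ref{perturb}\,(2) and (3), with $M>N$, on a compact interval containing $[0,T]$ in its interior. For large $R$ we get $V_R\ge\lambda g_R/2$ and $\Hc_R<E_0+2\mu$, and $\psi_R\to\psi$. Proposition~\ref{wild} then gives a wild datum whose solutions have energy $E_0+2\mu$ and are arbitrarily close to $\psi$ in $C([0,T];Y)$. By Lemma~\ref{energy} and \eqref{dist}, they can be chosen with $d(\phi(t),\psi(t))\le C\sqrt\mu$ on $[0,T]$. It remains to take $\mu$ small.

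Now let $u$ be a ground state of $-\Delta u-u\Delta|u|^2+\omega u=|u|^{p-1}u$, where $\omega>0$, $p>1$, and $p<\frac{3N+2}{N-2}$ if $N\ge3$. By \cite[Theorem 1.2]{CJS}, up to a constant phase $u$ is positive, of class $C^2$, and exponentially decreasing. The function $v=\int_0^u\sqrt{1+2s^2}\,ds$ solves
\[
\Delta v=\big(\Theta_1(v)+v^{p-1}\Theta_2(v)\big)v
\]
with $\Theta_1,\Theta_2$ smooth. By Harnack's inequality, $v(x+\cdot)/v(x)$ is bounded above and below on the unit ball, uniformly in $x$. Interior elliptic estimates for this quotient give $|\partial^\alpha v|\le C_\alpha v$, and hence $|\partial^\alpha u|\le C_\alpha u$. So $u$ and $u^{p-1}$ belong to $\Sc$, and $e^{i\omega t}u$ is a regular solution.

\smallskip\noindent$\bullet$ Assertion iii).
The function $g_*=g*\kappa$ is comparable to $g$ and satisfies $|\partial^\alpha g_*|\le C_\alpha\langle x\rangle^{-N-1-|\alpha|}$. For $0<\mu<1$ put
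\[
W=\mu\,\langle t\rangle^{-N-2}g_*(x/\langle t\rangle).
\]
Let $\psi$ be any nonzero solution of \eqref{lin} with $\|\psi(0)\|_{(k_0)}<\eta\le1$. The operators $\partial_j$ and $x_j+2it\partial_j$ commute with $i\partial_t+\Delta$. Their iterated commutators with $W$ are bounded by $C\langle t\rangle^{-N-2}$, which is integrable. So any product of at most $k_0$ of them, applied to $\psi$, has $L^2$ norm at most $C\eta$ for all $t$. For $t\ge1$ write
\[
\psi=t^{-N/2}e^{i|x|^2/4t}\,w(t,x/t).
\]
The previous bounds give $\|w(t)\|_{(k_0)}\le C\eta$. Using Lemma~\ref{linear} for $|t|\le1$, we deduce that $\rho=|\psi|^2$ satisfies, for all $t\ge-1$,
\[
\rho\le C\eta^2,\qquad|\ell'(\rho)\Delta\ell(\rho)|\le C\eta^2\langle t\rangle^{-N-2}g(x/\langle t\rangle).
\]
If $\eta^2$ is a small multiple of $\mu$, then $W/2\le V\le2W+C\rho$. Consequently $\Hc<E:=C_1\mu$ on $[-1,\infty)$, with $C_1$ independent of $\mu$. This holds for an open set of data, so (A3) is satisfied. Taking a small Gaussian as $\psi(0)$, we obtain an analytic subsolution. Proposition~\ref{wild}\,(2) gives data which are wild on $[0,\infty)$, have energy $C_1\mu$, and are $O(\sqrt\mu)$ in $L^2\cap L^\infty$. They tend to $0$ in $X$ with $\mu$.\qed

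\medskip
\noindent{\it Proof of Theorem~\ref{global}.}
By Theorem~\ref{relax}, it suffices to find an admissible subsolution on $(0,\infty)$ with $\psi(0)=a_0$. Let $G_0=G(a_0)$. Applying \eqref{Glip} to translates of $a_0$, we get $|G_0*\kappa_n-G_0|\le Cn^{-\gamma}g$ for real $n\ge1$. Let $\xi$ be a smooth function equal to $1$ for $t\le1/4$ and to $0$ for $t\ge1/3$. With $n=|\log t|$, put
\[
W=W^0+W^1,\qquad W^0=\xi(t)\big(n^{-\gamma/2}g-G_0*\kappa_n\big),\qquad W^1=\lambda(t)\,g_{R(t)} .
\]
Here $\lambda\ge0$ and $R\ge1$ are smooth functions still to be chosen, with $\lambda=0$ near $t=0$ and
\begin{equation}\label{flatW}
\|\nabla W^1(t)\|_{C^{k_0+2}}\le1 .
\end{equation}
Near $t=0$ we have $\|W^0(t)\|_{C^k}\le C_k|\log t|^k$, which is integrable. Thus \eqref{lin} has a solution $\psi\in C([0,\infty);\Sc)$ with datum $a_0$. Let $\mathcal B$ be the open unit ball around $a_0$ for $\|\cdot\|_{(k_0+2)}$, with $0$ removed. By Lemma~\ref{linear} and \eqref{flatW}, all solutions with data in $\mathcal B$ are bounded in this norm, locally in time, \emph{independently of $\lambda$ and $R$}.

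Let $\theta(t)=\int_0^t\lambda$. Since $|W^1-\lambda|\le C|x|$, the equation for $e^{i\theta}\psi$ gives $\|e^{i\theta}\psi(t)-a_0\|_{(k_0)}\le C\sqrt t$ for $t\le1/4$. By \eqref{Glip}, there is $t_*>0$, independent of $\lambda$ and $R$, such that
\[
\tfrac12n^{-\gamma/2}g\le W^0+G(\psi)\le2n^{-\gamma/2}g\qquad(0<t\le t_*).
\]
For $t\ge t_*$, all solutions $\psi'$ with data in $\mathcal B$ satisfy $|W^0+G(\psi')|\le\Lambda(t)g$, where $\Lambda$ is continuous and independent of $\lambda$ and $R$. We now choose $\lambda\ge\Lambda+1$ on $[t_*,\infty)$, and then $R(t)$ so large that \eqref{flatW} holds.

With these choices $\psi$ is a subsolution on $(0,\infty)$, and $\Hc(t)\to\E(a_0)$ as $t\to0$. The solutions with data in $\mathcal B$ are subsolutions on $[t_*,\infty)$, and their total energies are bounded there by a single continuous function. Their values at $t_*$ form a neighbourhood of $\psi(t_*)$ in $\Sc$. So there is a continuous $E$, with $E(0)=\E(a_0)$, for which (A1)--(A3) hold.\qed

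\medskip
\noindent{\it Proof of Theorem~\ref{hprinciple}.}
On $[-1,T+1]$ we have $U+G(\psi)\ge-\Lambda g$ for some $\Lambda>0$. Apply Lemma~\ref{perturb}\,(2) with $W=U$, $t_0=0$ and $\lambda=\Lambda+1$. For large $R$, the function $\psi_R$ is a subsolution with $V_R\ge g/2$, and $\psi_R\to e^{-i\lambda t}\psi$ in $C([0,T];\Sc)$. We apply Proposition~\ref{wild}\,(1) to each $\psi_R$, with any $E>\max\Hc_R$.\qed

\section{Weak-strong uniqueness}\label{sec:ws}

We use the relative energy method, in the spirit of \cite{Da,St}.

\medskip
\noindent{\it Proof of Theorem~\ref{weakstrong}.}
Write $(u,v)=\Re\int u\overline v$. The equation reads $(i\phi_t,z)=\E'(\phi)z$ for $z\in H^1\cap L^\infty$. Put $w=\phi-\psi$. The integrand in \eqref{Aform} is smooth in the function and quadratic in its gradient, and $\phi$, $\psi$, $\nabla\psi$ are bounded. Taylor's formula therefore gives
\begin{gather}
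\big|\E'(\phi)z-\E'(\psi)z-\E''(\psi)(w,z)\big|\le C\|z\|_{W^{1,\infty}}\|w\|_{H^1}^2,\label{taylor}\\
\E(\phi)-\E(\psi)-\E'(\psi)w\ge\tfrac14\|\nabla w\|_2^2-C\|w\|_2^2 .\label{coercive}
\end{gather}
By invariance under time translations and phase rotations, both $z=\psi_t$ and $z=i\psi$ solve the linearized equation $(iz_t,\cdot)=\E''(\psi)(z,\cdot)$. In both cases $z\in L^\infty(0,T;H^k)$ and $z_t\in L^\infty(0,T;L^2)$, while $w_t\in L^\infty(0,T;H^{-1}+L^1)$. Since $H^k\subset W^{1,\infty}$, a mollification in space justifies the identity
\[
\frac d{dt}(iz,w)=\E''(\psi)(w,z)-\E'(\phi)z+\E'(\psi)z .
\]
As $w(0)=0$, we deduce from \eqref{taylor} that
\[
|(i\psi_t,w)|+|(\psi,w)|\le C\int_0^t\|w\|_{H^1}^2\,ds .
\]
The solution $\psi$ conserves mass and energy. Hence the hypotheses on $\phi$ and \eqref{coercive} give, for a.e.\ $t$,
\[
\|w\|_2^2\le-2(\psi,w),\qquad\tfrac14\|\nabla w\|_2^2\le C\|w\|_2^2-(i\psi_t,w).
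\]
Gronwall's lemma yields $w=0$.\qed

\begin{remark}\label{EK}
By \eqref{madelung}, smooth non-vanishing solutions of \eqref{eq} are irrotational flows of an Euler--Korteweg system. For that system, Donatelli, Feireisl and Marcati \cite{DFM} constructed infinitely many weak solutions by fixing the density and letting the solenoidal part of the momentum oscillate. Their flows carry vorticity and so do not come from a wave function. Conversely, our solutions need not conserve the momentum $\Im\int\overline\phi\nabla\phi$. To see this, choose $U$ in Theorem~\ref{hprinciple} so that the momentum of $\psi$ varies. For fixed large $R$, the conservative solutions converge to $\psi_R$ strongly in $L^2$ and weakly in $H^1$, so their momentum varies too.
\end{remark}

\begin{remark}\label{open}
Two questions are not settled here. The first is whether every $a_0\in X$ has a conservative solution, or even a weak one. By Theorem~\ref{relax}, this would follow from the existence of a suitable admissible subsolution, provided $a_0\in X\cap Y$. The second is whether the classical flow extends continuously to $X$ in some dimensions. Theorem~\ref{main} shows that, if it does, the extension cannot be characterized by continuity in the energy space and the conservation of mass and energy.
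\end{remark}

\end{document}
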